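\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\bS}{\overline{S}}
\newcommand{\prt}{\partial}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbG}{\mathbb{G}}
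\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcO}{\mathcal{O}}

\title[K-stability of Fano WCIs of index 1]{K-stability of Fano weighted complete intersections of index 1 in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every well-formed and quasismooth $\mbQ$-Fano weighted complete intersection of index $1$ and dimension at least $3$ is K-stable, with no further condition on its codimension, weights or singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are defined over $\mbC$.
A \emph{$\mbQ$-Fano variety} is a projective klt variety with ample anticanonical divisor.
Let
\[
X = X_{d_1,\dots,d_c} \subset \mbP(a_0,\dots,a_{n+c})
\]
be a well-formed and quasismooth weighted complete intersection (WCI).
Then $-K_X = \mcO_X(\iota_X)$, where $\iota_X = \sum a_l - \sum d_j$ is the \emph{index} of $X$, and $X$ is $\mbQ$-Fano when $\iota_X > 0$.

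Kim, Okada and Won \cite{KOW} conjectured that birational rigidity implies K-stability.
A birationally rigid $X$ of dimension $3$ has index $1$, and for such $X$ the conjecture follows from the two results below.

\begin{Thm}[{\cite{CO}}]
A well-formed and quasismooth terminal Fano $3$-fold weighted hypersurface of index $1$ is K-stable.
\end{Thm}

\begin{Thm}[{\cite{Okada}}]
A birationally rigid, well-formed and quasismooth terminal Fano $3$-fold WCI of codimension $2$ is K-stable.
\end{Thm}

Morita then treated the $66$ families of codimension $2$ that are not birationally rigid.
Together with the smooth cases of \cite{Zhuang,AZ23}, this gave the following.

\begin{Thm}[{\cite[Corollary~1.2]{Morita}}]
A well-formed and quasismooth terminal Fano $3$-fold WCI of index $1$ is K-stable.
\end{Thm}

These results rest on the list of the $181$ families of terminal $3$-folds of index $1$.
Beyond that list, the literature contains partial results.
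For smooth complete intersections of index $1$ in ordinary projective space, K-stability is proved for hypersurfaces in \cite{Fujita}, for $n \ge 10c$ in \cite{Zhuang}, for multidegree $(2,n)$ in \cite{Hu}, and for general members in \cite{CDG}.
Weighted hypersurfaces are studied in \cite{JK,ST,CFST} under conditions on the weights.
For instance, \cite{CFST} covers those of index $1$ with at most two weights greater than $1$.

Our main result is that the condition on the index is enough by itself.

\begin{Thm}
\label{thm:main}
Let $X$ be a well-formed and quasismooth $\mbQ$-Fano weighted complete intersection of index $1$, of any dimension $n \ge 3$ and any codimension.
Then $X$ is K-stable.
\end{Thm}

The singularities of $X$ need not be terminal or canonical, and a degree $d_j$ is allowed to coincide with a weight.
By \cite[Theorem~1.6]{LXZ} and \cite[Corollary~1.3]{BX}, we obtain:

\begin{Cor}
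Every $X$ as in \emph{Theorem~\ref{thm:main}} admits a K\"ahler--Einstein metric and has finite automorphism group.
\end{Cor}

\begin{Rem}
Theorem~\ref{thm:main} fails for index $2$.
For $a \ge 2$, a general $X_{a+1,a+1} \subset \mbP(1,1,1,1,a,a)$ is a well-formed and quasismooth $3$-fold of index $2$.
It has a curve of $\frac{1}{a}(1,1)$ singularities, and $(-K_X)^3 > 8$.
K-semistability would imply $(-K_X)^3 \le 64/a$ by \cite{Liu}, so $X$ is K-unstable for $a \ge 8$.
\end{Rem}

The proof does not use any list of families.
If $X$ is not K-stable, the theory of optimal degenerations \cite{BLZ,LXZ} provides a divisorial valuation $v$ computing $\delta(X) \le 1$.
We extend $v$ to the ambient space by giving the defining polynomials values $\lambda_1,\dots,\lambda_c$.
For large $\lambda$ the extension induces the original filtration on the ring of $X$.
If this persisted for small $\lambda$, a Wronskian estimate on the ambient space would give a contradiction.
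The obstruction to decreasing $\lambda_j$ is a pole of a vector field on the degenerate ambient space.
Quasismoothness and K-semistability together force such a pole to come from quadratic terms in the equation of top degree.
These terms can indeed destabilize, as in the remark above, and we show that for index $1$ there are too few of them to do so.

We borrow several ideas.
Lemma~\ref{lem:adj} is the adjunction argument of Abban and Zhuang \cite{AZ22}, carried out on affine cones.
The use of Wronskians in Lemma~\ref{lem:wronski} is classical.
Vanishing on a surface is used in Proposition~\ref{prop:arc} in the manner of Lipman's treatment of the Brian\c{c}on--Skoda theorem \cite{Lipman}.

The paper is organized as follows.
Numerical and valuative preliminaries are collected in \S\ref{sec:prelim}.
The extensions of $v$ are constructed in \S\ref{sec:ext}.
Poles are studied through quasismoothness in \S\ref{sec:arcs}, and through K-semistability in \S\ref{sec:Kss}.
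Theorem~\ref{thm:main} is proved in \S\ref{sec:proof}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Basics on weights and degrees}

Let $X$ be as in Theorem~\ref{thm:main}, defined by $f_1,\dots,f_c \in P \coloneqq \mbC[x_0,\dots,x_{n+c}]$.
We put $R \coloneqq P/(f_1,\dots,f_c)$ and $C_X \coloneqq \Spec R$, and we assume
\[
a_0 \le \dots \le a_{n+c} \eqqcolon M, \qquad d_1 \le \dots \le d_c.
\]
We set $N \coloneqq n+1 = \dim C_X$.
Well-formedness is used only through the fact that $\mbG_m$ acts freely on $C_X$ in codimension $1$.
Eliminating variables does not change $R$, so we assume that no $f_j$ has a linear term.

For a set $I$ of $c$ indices, let $\Delta_I \coloneqq \det(\prt f_j/\prt x_l)_{l \in I}$, and let $dx_{I^c}$ be the product of the $dx_l$ with $l \notin I$.
The form $\omega = \pm dx_{I^c}/\Delta_I$ generates the canonical module of $R$ and has degree $1$, that is,
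\begin{equation}
\label{eq:index}
\sum\nolimits_{l \notin I} a_l = 1 + \deg \Delta_I.
\end{equation}
Let $\Crit \subset \mbA^{N+c}$ be the common zero locus of the $\Delta_I$.
Quasismoothness means $\Crit \cap C_X = \{0\}$, so the map $f = (f_1,\dots,f_c) \colon \Crit \to \mbA^c$ is finite.

\begin{Def}
A variable $x_l$ is \emph{low} if $a_l < d_1$, and \emph{big} if $a_l > d_c/2$.
Let $k$ be the number of big variables and $\nu$ the number of variables of weight $1$.
\end{Def}

Only low variables occur in $f_1$.
Hence \emph{a point at which all low variables vanish lies in $\Crit$}, and the origin is the only such point of $C_X$.
The coordinate subspace $V$ spanned by the big variables is contained in $C_X$.
In particular, if $k \ge 1$ then all variables are low.
On $V$, each $\prt f_j/\prt x_l$ restricts to a linear form, which is zero if $x_l$ is big.

We use the following form of the bound on the codimension of determinantal loci.
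Suppose that a $p \times q$ matrix of polynomials vanishes at the origin and has rank $p$ at every other point of a cone $W \ne \{0\}$.
Then
\begin{equation}
\label{eq:det}
q \ge p + \dim W - 1.
\end{equation}

When no degree equals a weight, the first two assertions below can be found in \cite{IF,CCC}.

\begin{Lem}
\label{lem:num}
\begin{enumerate}
\item $d_j > a_{n+j}$ for all $j$. In particular $d_c > M$.
\item $c \le n$.
\item $k \le c-1$.
\item If $c = n$ and $d_c \ge 2M$, then $\nu \le c-1$ or $d_c = 2$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Otherwise $f_1,\dots,f_j$ vanish on the span of $x_{n+j},\dots,x_{n+c}$, which therefore contains a nonzero point of $C_X$.
This is impossible since none of these variables is low.

(2) Let $i \ge n$ be maximal such that the span of $x_i,\dots,x_{n+c}$ contains a nonzero point $\mathsf{p} \in C_X$, and put $e \coloneqq n+c-i$.
For $0 \le j < e$, at least $j+1$ equations are nonzero on the span of the last $j+1$ variables.
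Thus $d_{c-j} \ge 2a_{n+c-j} \ge a_{n+c-j} + a_i$.
There are also distinct variables $y_1,\dots,y_{c-e}$ with $(\prt f_j/\prt y_j)(\mathsf{p}) \ne 0$, so $d_j \ge \deg y_j + a_i$ for $j \le c-e$.
Put $\sigma \coloneqq \sum_{l > i} a_l + \sum \deg y_j$.
Then $\sum d_j \ge \sigma + c a_i$ and $\sum a_l \le \sigma + N a_i$.
Hence $c < N$.

(3) Suppose $k \ge c$, and let $M = \alpha_1 \ge \dots \ge \alpha_k$ be the big weights.
If there are $p \ge 1$ equations of degree $d$ and $q \ge 1$ big variables of weight $\alpha$, then \eqref{eq:det} gives at least $p+q-1$ variables of weight $d - \alpha$.
Using this for $d = d_c$ and for $\alpha = M$, we find $k+c-1$ distinct variables that are not big, of weights $d_c - \alpha_i$ ($i \le k$) and $d_j - M$ ($j < c$).
Besides these and the big ones, there are $N+1-2k \ge 0$ variables.
Therefore
\[
1 = \sum a_l - \sum d_j \ge (k-1)d_c - (c-1)M + (N+1-2k) \ge N - c.
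\]
Thus $N + 1 \ge 2k \ge 2c \ge 2(N-1)$, contrary to $N \ge 4$.

(4) Suppose $\nu \ge c$.
Then $\sum a_l = c + a_n + \sum_j a_{n+j}$, and (1) gives $\sum d_j \ge (c-1) + M + \sum_j a_{n+j}$.
Hence $a_n = M$, $d_c = 2M$, and $d_j = M+1$ for $j < c$.
If $M \ge 2$, then $f_1,\dots,f_{c-1}$ vanish on the span of $x_n,\dots,x_{n+c}$.
This span then contains a divisor of $C_X$ fixed by $\mu_M$, which is impossible.
\end{proof}

The next lemma is needed only in \S\ref{sec:case3}.

\begin{Lem}
\label{lem:border}
Suppose that $c = n$, $d_c < 2M$ and $\nu \ge c-2$.
Then $\nu = c-2$, $M \ge 4$ and $d_c - M > d_c/4$.
Moreover, either $k \le c-2$, or there is an integer $e \ge 1$ with
\[
a_\nu = 1+e, \qquad d_c = M + 1 + 2e, \qquad M \le 1 + 6e.
\]
\end{Lem}

\begin{proof}
The $x_{n+c}$-axis lies in $C_X$.
Quasismoothness along it gives distinct variables $y_1,\dots,y_c$ of weights $b_j \coloneqq d_j - M < M$ whose Jacobian minor is nonzero there.
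Let $z_1,\dots,z_c$ be the remaining variables other than $x_{n+c}$, of weights $M - e_l$ with $0 \le e_1 \le \dots \le e_c$.
The index is $1$, so $\sum e_l = M-1$.
By well-formedness at least two $e_l$ are nonzero, so no $z_l$ has weight $1$.
Thus exactly $f_1,\dots,f_\nu$ have degree $M+1$, and $\nu \ge c - 2 \ge 1$.

If $e_1 = 0$, then \eqref{eq:det} on the span of $x_{n+c}$ and $z_1$ gives $\nu+1$ variables of weight $1$.
Hence all $e_l$ are positive and $M \ge 4$.
As $c \ge 3$, we have $e_l + e_{l'} < M-1$ for all $l \le c-1$ and all $l'$.
It follows that $f_1,\dots,f_\nu$ vanish on the span $\Pi$ of $z_1,\dots,z_{c-1}$.
Their derivatives are nonzero on $\Pi$ only for variables of weights $1+e_l$ with $l \le c-1$, and such variables are among $y_{\nu+1},\dots,y_c$.
We have $\dim (C_X \cap \Pi) \ge \max\{\nu,k\} - 1$.
If $\nu \ge 2$, then \eqref{eq:det} gives
\[
2 \ge c - \nu \ge \nu + \max\{\nu,k\} - 2,
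\]
so that $\nu = 2$, $c = 4$ and $k \le 2$.
Otherwise $\nu = 1$ and $c = 3$.

If $k \le c-2$, then three of the $z_l$ are not big.
Thus $3(M - d_c/2) \le M-1$, which gives $d_c - M > d_c/4$.

It remains to treat $(c,\nu,k) = (3,1,2)$.
Put $e \coloneqq e_1$.
Since $z_1$ is big, we have $b_3 < M - 2e$, and there are distinct variables of weights $1+e$, $b_2+e$ and $b_3+e$, none of them big.
The first is $y_2$ or $y_3$, so $b_2 \le 1+e$.
The third is one of $z_2$, $z_3$, and the other one then has weight $M+1-b_3 > 1 + 2e \ge b_2 + e$.
So the second is $y_3$.
Since $b_2 \ge 2$, we get $b_2 = 1+e$, $b_3 = 1+2e$ and $a_1 = 1+e$.
Finally, $M+1-b_3 \le d_c/2$ gives $M \le 1+6e$, and then $d_c \le 2+8e < 4b_3$.
\end{proof}

\subsection{Log discrepancies of top forms}

By a \emph{valuation} of a function field $L/\mbC$ we mean $u = q \ord_E$, where $E$ is a prime divisor on a model of $L$ and $q \in \mbQ_{\ge 0}$.
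The restriction of $u$ to a subfield is again of this form.
For a nonzero rational top form $\theta$, we put $A_\theta(u) \coloneqq q(\ord_E \theta + 1)$.
A \emph{Gauss extension} of a valuation of $L'$ to a purely transcendental extension $L'(\phi_1,\dots,\phi_p)$ is one for which the value of a polynomial in the $\phi_i$ is the least value of its terms.

\begin{Lem}
\label{lem:forms}
Let $\theta'$ be a top form of a subfield $L' \subset L$, and suppose that $\theta = \theta' \wedge \dlog \phi_1 \wedge \dots \wedge \dlog \phi_p$ is a nonzero top form of $L$.
Then $A_\theta(u) \ge A_{\theta'}(u|_{L'})$.
Equality holds if $u$ restricts to a Gauss extension on $L'(\phi_1,\dots,\phi_p)$.
\end{Lem}

\begin{proof}
The module of logarithmic $1$-forms at the generic point of $E$ contains every $\dlog \phi$.
It has the basis $(\dlog z_i)$ whenever $u(z_1) \ne 0$ and the other $z_i$ lift a transcendence basis of the residue field.
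Write $\theta' = g \bigwedge \dlog z'_i$ with such a system $(z'_i)$ for $L'$, or with any transcendence basis if $u|_{L'}$ is trivial.
Then $A_{\theta'}(u|_{L'}) = u(g) \le A_\theta(u)$.
In the Gauss case, suitable monomials in the $z'_i$ and $\phi_i$ form such a system for $L$.
\end{proof}

Taking $L' = \mbC$, we get
\begin{equation}
\label{eq:forms}
A_{d\phi_1 \wedge \dots \wedge d\phi_p}(u) \ge \sum u(\phi_i).
\end{equation}
Suppose that $L$ is the fraction field of a graded domain and that $u$ is $\mbG_m$-invariant.
For $q \in \mbQ$, adding $q \deg$ to the values of homogeneous elements gives a valuation $u + q \deg$.
The equality case shows that $A_\theta(u + q\deg) = A_\theta(u) + q \deg \theta$ for homogeneous $\theta$.

\subsection{Methods for estimating $S$-invariants}

Let $G$ be a finitely generated graded domain with $G_0 = \mbC$ and $G_m \ne 0$ for $m \gg 0$.
For a valuation $w$ of $\Frac G$, we put
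\[
\bS_G(w) \coloneqq \dim G \cdot \lim_{m \to \infty} \frac{\max \sum_i w(g_i)}{m \dim G_m},
\]
where $(g_i)$ runs over the bases of $G_m$.
This is the usual $S$-invariant \cite{BJ} multiplied by $\dim G$.
The maximum is attained by the bases compatible with $w$, and any two filtrations have a common compatible basis \cite[Lemma~3.1]{AZ22}.

Let $z_1,\dots,z_p$ be a homogeneous regular sequence, and let $g$ run over lifts of a homogeneous basis of $G/(z_1,\dots,z_p)$.
The elements $z^\alpha g$ of degree $m$ form a basis of $G_m$, and $\dim G_{m - e \deg z_i}$ of them have $\alpha_i \ge e$.
Summing over $e$, we see that
\begin{equation}
\label{eq:mean}
\text{the mean of $\alpha_i$ is asymptotic to } \frac{m}{\dim G \cdot \deg z_i}.
\end{equation}
In particular,
\begin{equation}
\label{eq:regseq}
\bS_G(w) \ge \sum w(z_i)/\deg z_i \quad \text{if $w \ge 0$ on $G$}.
\end{equation}

We write $dx \coloneqq dx_0 \wedge \dots \wedge dx_{n+c}$.
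For $r_1,\dots,r_c \ge 0$, let $\Gamma(r_1,\dots,r_c)$ be $1 - 1/a_\nu$ times the sum of the $c-\nu$ smallest $r_j$.
This is understood to be $0$ if $\nu \ge c$.
Note that $a_\nu \ge 2$ if $\nu < c$.

\begin{Lem}
\label{lem:wronski}
Let $u$ be a valuation of $\Frac P$ with $u \ge 0$ on $P$.
Then $\bS_P(u) \le A_{dx}(u)$.
If the center of $u$ is not contained in $\Crit$, then
\[
\bS_P(u) \le A_{dx}(u) - \Gamma(u(f_1),\dots,u(f_c)).
\]
\end{Lem}

\begin{proof}
For a derivation $D$, put $u(D) \coloneqq \min_\phi (u(D\phi) - u(\phi))$.
This is the norm dual to the lattice of logarithmic $1$-forms.
It has an orthogonal basis of the form
\[
D_l = \prt/\prt x_l + \sum\nolimits_{l' > l} c_{ll'} \, \prt/\prt x_{l'}, \qquad c_{ll'} \in \Frac P.
\]
Put $W_l \coloneqq -u(D_l)$.
Then $\sum W_l = A_{dx}(u)$, and $W_l \ge 0$ since $D_l x_l = 1$.

The operator $D^\alpha = \prod D_l^{\alpha_l}$ differs from $\prt^\alpha$ by a combination of operators $\prt^\beta$ with $|\beta| < |\alpha|$, or with $|\beta| = |\alpha|$ and $\sum l\beta_l > \sum l\alpha_l$.
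Let $(\phi_i)$ be a basis of $P_{\le m}$, and let $\alpha$ run over the exponents with $\deg x^\alpha \le m$.
The other $\prt^\beta$ kill $P_{\le m}$, so $\det(D^\alpha \phi_i) = \det(\prt^\alpha \phi_i) \in \mbC^*$.
Hence $\sum_i u(\phi_i) \le \sum_\alpha \sum_l \alpha_l W_l$.
By \eqref{eq:mean},
\[
\bS_P(u) \le \sum W_l/a_l \le A_{dx}(u).
\]

Now suppose that $\nu < c$ and that the center is not contained in $\Crit$.
The columns $l \ge \nu$ of the Jacobian matrix contain a minor of size $c - \nu$ with value $0$.
Let $J$ be its set of rows.
Up to sign this minor is $\det(D_l \phi)_{l \ge \nu}$, where $\phi$ runs over the $f_j$ with $j \in J$ and over the unused variables $x_l$ with $l \ge \nu$.
Thus $\sum_{l \ge \nu} W_l \ge \sum_{j \in J} u(f_j)$.
The second assertion follows, since $\sum W_l/a_l \le \sum W_l - (1-1/a_\nu)\sum_{l \ge \nu} W_l$.
\end{proof}

\subsection{Known results on optimal degenerations}
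\label{sec:opt}

\emph{From now on we assume that $X$ is not K-stable.}
Then $\delta \coloneqq \delta(X) \le 1$.
We use the following results.

\begin{itemize}
\item The number $\delta$ is rational, and $\delta = A_X(E)/S_X(E)$ for some prime divisor $E$ over $X$ \cite[Theorem~1.2]{LXZ}.
\item Let $H \coloneqq \dv(h)/\deg h$, where $h \in R$ is general of sufficiently divisible degree.
Then $(X,(1-\delta)H)$ is K-semistable \cite[Theorem~1.8]{LXZ}.
\item A divisor over a K-semistable log Fano pair whose log discrepancy equals its $S$-invariant induces a special test configuration with zero Futaki invariant \cite[Theorem~4.1]{BX}.
The central fiber of such a configuration is a K-semistable log Fano pair \cite[Lemma~3.1]{LWX}.
\end{itemize}

Since $H$ does not contain the center of $E$, the last item applies to $E$ and $(X,(1-\delta)H)$.
Let $\mathcal{X}$ be the test configuration and $(X_0,(1-\delta)H_0)$ its central fiber.

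Let $v$ be the $\mbG_m$-invariant valuation of $\Frac R$ with $v(g) = \ord_E(\dv g)$ for homogeneous $g$.
Put $A \coloneqq A_X(E) = A_\omega(v) > 0$.
Then
\begin{equation}
\label{eq:destab}
\bS_R(v) = N S_X(E) \ge NA.
\end{equation}
The sheaves $\mcO_{\mathcal{X}}(-mK_{\mathcal{X}})$ are Cohen--Macaulay \cite[Corollary~5.25]{KM}, and they have no higher cohomology for $m \ge 0$ by Kawamata--Viehweg vanishing.
Hence $R_0 \coloneqq \gr_v R$ is the full anticanonical ring of the $\mbQ$-Fano variety $X_0$.
It is a normal Gorenstein domain with two gradings: the degree, and the \emph{$v$-weight} $\wt$.
The generator $\omega_0$ of its canonical module has degree $1$.
It has $v$-weight $A$, because it is invariant under the natural lift of the $\mbG_m$-action on $X_0$, which corresponds to the grading $\wt - A\deg$.

We make two conventions.
First, we choose homogeneous coordinates so that \emph{the sum of the $v(x_l)$ over the low variables is maximal}.
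This is possible because $v$ takes finitely many values in each degree.
Note that $v(x_l) = 0$ for some low variable.
Second, all statements below are unchanged when $v$, $A$ and the auxiliary parameters are multiplied by a common positive integer.
We use this to make finitely many rational exponents integral whenever needed.

\section{Extensions to the ambient space}
\label{sec:ext}

This section constructs a family of extensions of $v$ to $P$ and describes their graded rings.

Fix $I_0$ such that $\Delta \coloneqq \Delta_{I_0}$ satisfies $v(\Delta) = 0$, and let $\Delta_0 \in R_0$ be the initial form of $\Delta$.
The $x_l$ with $l \notin I_0$ and the $f_j$ are \'etale coordinates on $(\Delta \ne 0)$.
Taylor expansion along $C_X$ in these coordinates gives an injective homomorphism
\[
P \to R[1/\Delta][[F_1,\dots,F_c]], \qquad \phi \mapsto \sum \phi_\alpha F^\alpha,
\]
with $f_j \mapsto F_j$ and $\phi_0 = \phi|_{C_X}$.
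All $v(\phi_\alpha)$ are nonnegative.
For $\lambda \in \mbQ_{>0}^c$, we define
\[
v_\lambda(\phi) \coloneqq \min_\alpha \, (v(\phi_\alpha) + \alpha \cdot \lambda), \qquad G_\lambda \coloneqq \gr_{v_\lambda} P \subset R_0[1/\Delta_0][F_1,\dots,F_c].
\]
Here $F_j$ has degree $d_j$ and $v$-weight $\lambda_j$.
We write $\ini(\phi)$ for the initial form of $\phi$, and $|\lambda| \coloneqq \sum \lambda_j$.
On the field generated by the \'etale coordinates, $v_\lambda$ is a Gauss extension.
So $v_\lambda$ is a valuation in our sense, and Lemma~\ref{lem:forms} gives
\begin{equation}
\label{eq:Alambda}
A_{dx}(v_\lambda) = A + |\lambda|.
\end{equation}

\begin{Def}
We call $\lambda$ \emph{admissible} if every homogeneous $g \in R$ has a homogeneous lift $\phi \in P$ with $v_\lambda(\phi) = v(g)$.
In this case, a \emph{pole} of $\prt_j \coloneqq \prt/\prt F_j$ is a prime divisor of $\Spec G_\lambda$ along which $\prt_j$ is not regular.
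\end{Def}

A low variable has only one lift, so $v_\lambda(x_l) = v(x_l)$ if $x_l$ is low and $\lambda$ is admissible.

\begin{Prop}
\label{prop:G}
Let $\lambda$ be admissible and $G = G_\lambda$.
\begin{enumerate}
\item The $F_j$ form a regular sequence in $G$, with quotient $R_0$.
The rings $G/(F_1,\dots,F_i)$, $0 \le i \le c$, are finitely generated normal Gorenstein domains.
\item $\bS_P(v_\lambda) \ge NA + \sum \lambda_j/d_j$.
\item $G[1/\Delta_0] = R_0[1/\Delta_0][F_1,\dots,F_c]$, and $\omega_0 \wedge dF_1 \wedge \dots \wedge dF_c$ generates the canonical module of $G$.
\item Every pole $B$ of $\prt_j$ is homogeneous for both gradings, and the functions $F_1|_B,\dots,F_c|_B$ are algebraically independent.
\end{enumerate}
\end{Prop}

\begin{proof}
Lift a homogeneous basis of $R$ compatible with $v$ to elements $\phi_i \in P$ with the same values.
The $f^\alpha \phi_i$ form a basis of $P$.
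Their initial forms $F^\alpha \ini(\phi_i)$ are linearly independent, as one sees from the terms of lowest order in $F$.
So they form a basis of $G$.
This proves (1), since normality and the Gorenstein property lift along a homogeneous regular sequence.
By \eqref{eq:mean} it also gives $\bS_P(v_\lambda) = \bS_R(v) + \sum \lambda_j/d_j$, and (2) follows from \eqref{eq:destab}.

The derivation $\Delta \, \prt/\prt f_j$ preserves $P$, so $\Delta_0 \prt_j$ preserves $G$.
By Taylor's formula
\begin{equation}
\label{eq:taylor}
g|_{F_j = 0} = \sum\nolimits_i (-F_j)^i \, \prt_j^i g/i!,
\end{equation}
we get $R_0 \subset G[1/\Delta_0]$.
This is the first part of (3).
Thus a generator of the canonical module of $G$ has the form $g \, \omega_0 \wedge dF_1 \wedge \dots \wedge dF_c$, where $g$ is a unit of $R_0[1/\Delta_0]$.
By adjunction $g\omega_0$ generates the canonical module of $R_0$, so $g$ is constant.

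By (3), a pole is a component of $\dv \Delta_0$.
The $F_j$ form a regular sequence in $G/(\Delta_0)$, so this ring is free over $\mbC[F_1,\dots,F_c]$.
This proves (4).
\end{proof}

\begin{Lem}
\label{lem:adm}
\begin{enumerate}
\item All sufficiently large $\lambda$ are admissible, and admissibility is preserved when any $\lambda_j$ is increased.
For rational $\epsilon > 0$, the admissible vectors with all $\lambda_j \ge \epsilon$ are the rational points of a finite union of closed rational polyhedra.
\item If $\lambda$ is admissible and $\prt_j$ has no pole for all $j$ in a set $J$, then $\lambda$ stays admissible when the $\lambda_j$ with $j \in J$ are slightly decreased.
\item If $\lambda$ stays admissible when $\lambda_j$ is slightly decreased, then $G_\lambda = G'[F_j]$, where $G'$ is the subring of elements not involving $F_j$.
\end{enumerate}
\end{Lem}

\begin{proof}
It suffices to test admissibility on finitely many $g$ whose initial forms generate $R_0$.
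For a lift $\phi$ of $g$, the condition is that $\alpha \cdot \lambda \ge v(g) - v(\phi_\alpha)$ for all $\alpha \ne 0$.
When all $\lambda_j \ge \epsilon$, only finitely many $\alpha$ matter, and each $v(\phi_\alpha)$ takes finitely many values as $\phi$ varies.
This proves (1).

In (2), the $\prt_j$ with $j \in J$ preserve $G_\lambda$ by normality.
By \eqref{eq:taylor}, each generator of $R_0$ lifts to an element $\ini(\phi) \in G_\lambda$ that involves none of these $F_j$.
For such $\phi$, the inequalities involving these $\lambda_j$ are strict, which proves (2).

In (3), take lifts that work for the smaller vector.
Their initial forms for $v_\lambda$ do not involve $F_j$, and they generate $G_\lambda$ together with $F_1,\dots,F_c$.
\end{proof}

\section{Poles and quasismoothness}
\label{sec:arcs}

In this section $\lambda$ is admissible, $Y \coloneqq \Spec G_\lambda$, and $B \subset Y$ is a pole of $\prt_j$.
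We show that $B$ produces a valuation that is large on all the variables, and we deduce an inequality.

\subsection{Arcs and discs}

The Rees algebra of $v_\lambda$ is the subalgebra of $P[t^{\pm 1}]$ spanned by the elements $t^{-\mu}\phi$ with $v_\lambda(\phi) \ge \mu$.
It is finitely generated, and $Y$ is the divisor $(t = 0)$ in its spectrum.
Let $\mcO$ be its local ring at the generic point of $B$.
Since $Y$ is normal, $\mcO$ is regular of dimension $2$.
Its completion is $\kappa[[t,\zeta]]$, where $\kappa = \mbC(B)$.
The elements $t^{-\lambda_i}f_i$ are units of $\mcO$.

Let $u$ be a valuation with $u(t) = 1$ that is nonnegative on $\mcO$.
Then $u \ge v_\lambda$ on $P$, and $u(f_i) = \lambda_i$.
Let $\tau_u$ be its log discrepancy with respect to $(\Spec \mcO, Y)$.
By \eqref{eq:Alambda}, the divisor of $t^{-A-|\lambda|} dx \wedge \dlog t$ is $-Y$.
Hence
\begin{equation}
\label{eq:Au}
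A_{dx \wedge \dlog t}(u) = A + |\lambda| + \tau_u.
\end{equation}

\begin{Def}
An \emph{arc} at $B$ is a Puiseux series $\gamma \in \overline{\kappa((t))}$ of positive order.
For $g \in \mcO$ we write $g(\gamma) \coloneqq g(t,\gamma)$, and we put
\[
\Phi(\gamma) \coloneqq \min_l \frac{\ord_t x_l(\gamma)}{a_l}, \qquad \bar{x}(\gamma) \coloneqq \bigl( t^{-a_l \Phi(\gamma)} x_l(\gamma) \bigr)_l \Big|_{t=0} \ne 0.
\]
A \emph{disc} is a series $\gamma + t^\tau \eta$, where $\tau \in \mbQ_{>0}$ and $\eta$ is an indeterminate.
The same definitions apply to discs, and $\bar{x}$ is then a polynomial map in $\eta$.
\end{Def}

For arcs and for discs, we have
\begin{equation}
\label{eq:fbar}
\Phi \le \min_i \lambda_i/d_i, \qquad
f_i(\bar{x}) =
\begin{cases}
F_i|_B & \text{if } \Phi = \lambda_i/d_i, \\
0 & \text{otherwise}.
\end{cases}
\end{equation}
The order along a disc $\gamma + t^\tau\eta$ is a valuation $u$ with $\tau_u = \tau$ (cf.\ \cite[Chapter~4]{FJ}).
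Indeed, log discrepancies for $(\Spec \mcO, Y)$ are unchanged by a finite extension of $\kappa$ and by extracting a root $t^{1/e}$.
After these operations, $u$ is monomial in $(t^{1/e}, \zeta - \gamma)$ with weights $(1/e,\tau)$.

\begin{Prop}
\label{prop:arc}
Suppose that $\lambda_j = A + (d_j-1)s$ with $s > 0$.
Then there is an arc $\gamma$ at $B$ such that $\Phi(\gamma) \ge s$ or $\bar{x}(\gamma) \in \Crit$.
\end{Prop}

\begin{proof}
Suppose that there is no such arc.
Put $a \coloneqq \prod a_l$.
The ideal $(x_l^{a/a_l})_l \subset \mcO$ is trivial off the closed point.
Let $Z \to \Spec \mcO$ be a composite of point blowups on which it becomes an invertible ideal $\mathfrak{b}$.
Let $U_I \subset Z$ be the open set where $\Delta_I^a$ generates $\mathfrak{b}^{\deg \Delta_I}$.
Every closed point of $Z$ lies on an arc $\gamma$, and some $\Delta_I$ is nonzero at $\bar{x}(\gamma)$.
So the $U_I$ cover $Z$.

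Let $u$ be the valuation of a component of $(t=0) \subset Z$, normalized by $u(t) = 1$, and put $\Phi \coloneqq \min u(x_l)/a_l$.
Then $\Phi < s$.
Indeed, $\Phi = 0$ for the strict transform of $Y$, and otherwise $\Phi = \Phi(\gamma)$ for an arc through a general point of the component.
If the component meets $U_I$, then $u(\Delta_I) = \Phi \deg \Delta_I$.

Use $t$, the $f_i$, and the $x_l$ with $l \notin I$ as coordinates.
Let $D^I$ be $t^{\lambda_j} \prt/\prt f_j$ in these coordinates, and let $\prt^I_l$ be $\prt/\prt x_l$.
Let $g = t^{-v_\lambda(\phi)}\phi$ with $\phi \in P$.
For $l \notin I$, we have
\[
(\prt^I_l g) \, \Delta_I \, dx \wedge \dlog t = \pm \, dg \wedge dx_{I^c \setminus \{l\}} \wedge df_1 \wedge \dots \wedge df_c \wedge \dlog t.
\]
By \eqref{eq:index}, \eqref{eq:forms} and \eqref{eq:Au}, a component meeting $U_I$ therefore satisfies
\[
u(\prt^I_l g) \ge (1-a_l)\Phi - A - \tau_u.
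\]
If it also meets $U_{I'}$, Cramer's rule gives $u(D^{I'}x_l) \ge \lambda_j + (a_l - d_j)\Phi$.
Since $D^{I'} - D^I = \sum_{l \notin I} (D^{I'}x_l) \prt^I_l$, we obtain
\[
u(D^{I'}g - D^I g) \ge \lambda_j - A - (d_j-1)\Phi - \tau_u > -\tau_u.
\]

Off $(t=0)$, the function $D^I g$ is regular on $U_I$.
Orders along divisors are integers, so the strict inequality above says that the differences $D^{I'}g - D^I g$ form a \v{C}ech cocycle of $t\,\mcO_Z(K_{Z/\mcO})$.
This sheaf has vanishing $H^1$.
Hence it has sections $g_I$ on $U_I$ such that the $D^I g - g_I$ glue to a rational function $g'$.
This function is regular off $(t = 0)$.
At the generic point of $Y$, which lies in $U_{I_0}$, it is regular with the same reduction as $D^{I_0}g$, namely $\prt_j \ini(\phi)$.
Thus $g' \in \mcO$ by normality, and $\prt_j \ini(\phi)$ is regular along $B$.
As $\phi$ is arbitrary, $B$ is not a pole, a contradiction.
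\end{proof}

\begin{Cor}
\label{cor:arc}
Suppose that $\lambda_j = A + (d_j-1)s$ with $s > 0$.
\begin{enumerate}
\item If $x_l$ is low and $v(x_l) = 0$, then $\ini(x_l)$ vanishes on $B$.
\item Suppose also that $\lambda_i \ge d_i s$ for all $i$.
Then there is an arc at $B$ with $\Phi \ge s$, and $\ini(x_l)$ vanishes on $B$ for every low variable with $v(x_l) < a_l s$.
\end{enumerate}
\end{Cor}

\begin{proof}
If $\bar{x}(\gamma) \in \Crit$, then $f(\bar{x}(\gamma)) \ne 0$, so $\Phi(\gamma) = \min \lambda_i/d_i$ by \eqref{eq:fbar}.
Hence there is always an arc with $\Phi \ge \min\{s, \min_i \lambda_i/d_i\} > 0$.
If $v(x_l) < a_l\Phi$, then $t^{-v(x_l)}x_l$ is not a unit of $\mcO$.
\end{proof}

\begin{Cor}
\label{cor:dA}
The vector $(d_1A,\dots,d_cA)$ is admissible.
\end{Cor}

\begin{proof}
Let $\sigma \ge A$ be minimal such that $(d_i\sigma)_i$ is admissible, and suppose $\sigma > A$.
By Lemma~\ref{lem:adm}(2), some $\prt_j$ has a pole $B$.
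We have $d_j\sigma = A + (d_j-1)s$ with $s > \sigma$, while all arcs satisfy $\Phi \le \sigma$.
So Proposition~\ref{prop:arc} gives an arc with $\bar{x} \in \Crit$.
By \eqref{eq:fbar} and Proposition~\ref{prop:G}(4), $f(\bar{x}) = (F_i|_B)_i$ is a generic point of $\mbA^c$.
This contradicts generic smoothness of $f$.
\end{proof}

\subsection{The basic inequality}

For $s \in \mbQ$, we define
\[
\tau(s) \coloneqq \max \{\, a_l s - v(x_l) \mid x_l \text{ is low} \,\}.
\]

\begin{Prop}
\label{prop:ineq}
Suppose that $\lambda_j = A + (d_j-1)s$ with $s > 0$, and that $r_i \coloneqq \lambda_i - d_i s \ge 0$ for all $i$.
Put $r \coloneqq A - s$.
Then
\[
nr + \sum r_i/d_i + \Gamma(r_1,\dots,r_c) \le \sum r_i + \tau(s) - s.
\]
\end{Prop}

\begin{proof}
By Corollary~\ref{cor:arc}, there is an arc $\gamma$ with $\Phi(\gamma) \ge s$.
If $x_l$ is low, then $x_l \in t^{v(x_l)}\mcO$, so $x_l(\gamma + t^\tau\eta) - x_l(\gamma)$ has order at least $v(x_l) + \tau$.
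Hence every low variable has order at least $a_l s$ along the disc with $\tau = \tau(s)$.
This disc satisfies $\Phi \ge s$.
Otherwise, by \eqref{eq:fbar}, its $\bar{x}$ would be a nonzero point of $C_X$ at which all low variables vanish.

The value $\Phi(\gamma + t^\tau\eta)$ is piecewise linear in $\tau$ and tends to $0$ as $\tau \to 0$.
Take the least $\tau$ for which it equals $s$, so that $0 < \tau \le \tau(s)$.
Let $u$ be the order along this disc.
By minimality, $\bar{x}$ is nonconstant in $\eta$.
On the other hand, $f(\bar{x})$ is constant in $\eta$, and $f$ is finite on $\Crit$.
Thus $\bar{x} \notin \Crit$.

Define a valuation of $\Frac P$ by $u'(\phi) \coloneqq u(\phi(t^{-a_0 s}x_0,\dots,t^{-a_{n+c}s}x_{n+c}))$.
It is nonnegative on $P$, it satisfies $u'(f_i) = r_i$, and its center is not contained in $\Crit$.
By Lemma~\ref{lem:forms} and \eqref{eq:Au},
\[
A_{dx}(u') \le A + |\lambda| + \tau - s\sum a_l \le r + \sum r_i + \tau(s).
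\]

Let $x$ be a low variable with $v(x) = 0$.
Since $G_\lambda$ is free over $\mbC[\ini(x)]$, the ring $P$ has a basis compatible with $v_\lambda$ consisting of elements $x^i\phi$.
We have $u(x^i\phi) \ge v_\lambda(x^i\phi) + is\deg x$.
By \eqref{eq:mean} and Proposition~\ref{prop:G}(2),
\[
\bS_P(u') \ge \bS_P(v_\lambda) + s - (N+c)s \ge Nr + \sum r_i/d_i + s.
\]
The assertion now follows from Lemma~\ref{lem:wronski}.
\end{proof}

\section{Poles and K-semistability}
\label{sec:Kss}

Let $\lambda$ be admissible and $G = G_\lambda$.
Our goal here is the following bound, which says that the polar locus cannot be cut out in small degree.

\begin{Thm}
\label{thm:pole}
Suppose that $\lambda_j \ge 2A$ and that $\prt_j$ has a pole.
Let $z \in G$ be nonzero and homogeneous for both gradings, with $\wt z < \lambda_j$.
Suppose that $z$ vanishes to order at least $o \ge 1$ along every pole of $\prt_j$.
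Then $\deg z \ge o\,d_j/2$.
If $\deg z = d_j/2$, then $\dv z$ is a prime divisor.
\end{Thm}

We first transfer the K-semistability of $(X_0,(1-\delta)H_0)$ to $G$.
Put $\Theta \coloneqq \omega_0 \wedge \dlog F_1 \wedge \dots \wedge \dlog F_c$.
Since $v(h) = 0$, the initial form $h_0 \in R_0$ of $h$ also lies in $G$.

\begin{Lem}
\label{lem:adj}
Let $w$ be a valuation of $\Frac G$ that is invariant for the grading by degree.
Then
\[
A_\Theta(w) \ge (1-\delta)\frac{w(h_0)}{\deg h} + \frac{\delta}{N}\Bigl( \bS_G(w) - \sum \frac{w(F_i)}{d_i} \Bigr).
\]
\end{Lem}

\begin{proof}
Replacing $w$ by $w + q\deg$ adds $q$ to both sides, so we may assume that $w \ge 0$ on $G$.
Given a nonzero $g \in G$, divide it by the largest possible power of $F_1$, set $F_1 = 0$, and continue in the same way with $F_2,\dots,F_c$.
Let $\alpha(g) \in \mbZ^c$ be the vector of exponents.
Take a basis of $G_m$ compatible both with $w$ and with the lexicographic filtration by $\alpha$.
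Let $\Pi$ be the product of its members, and put $(e_i) \coloneqq \alpha(\Pi)$.
Let $\Pi_i \in G/(F_1,\dots,F_i)$ be the element obtained from $\Pi$ after $i$ steps.

Fix a rational number $0 < \delta' < \delta$, and put $\epsilon \coloneqq \delta'(N+c)/(Nm\dim G_m)$.
By \eqref{eq:mean}, as $m \to \infty$ we have
\[
\epsilon e_i \to \frac{\delta'}{Nd_i} < 1, \qquad \epsilon \deg \Pi_c \to \delta', \qquad \epsilon \, w(\Pi) \to \frac{\delta'}{N}\bS_G(w).
\]
The element $\Pi_c$ is a product of bases of the spaces $(R_0)_{m - \sum \alpha_i d_i}$.
So $\dv(\Pi_c)/\deg \Pi_c$ is a convex combination of basis type divisors on $X_0$, in which those of bounded degree have total coefficient tending to $0$.

The thresholds of basis type divisors converge to the delta invariant \cite{FO,BJ}, and $\delta(X_0,(1-\delta)H_0) \ge 1$.
The resulting lower bound holds in all large degrees, not only in sufficiently divisible ones.
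Indeed, multiplication by an element of bounded degree embeds any graded piece into one of divisible degree, and the ratio of the dimensions tends to $1$.
Therefore $(X_0,(1-\delta)H_0 + \epsilon \dv \Pi_c)$ is log canonical for $m \gg 0$.

Consider the effective divisor
\[
\frac{1-\delta}{\deg h}\dv h_0 + \epsilon \dv \Pi_i + \sum\nolimits_{i' > i} (1 - \epsilon e_{i'})\dv F_{i'}
\]
on $\Spec G/(F_1,\dots,F_i)$.
For $i = c$ it gives the cone over the above pair, which is log canonical because the boundary has degree less than $1$.
The divisor at level $i-1$ contains $\dv F_i$ with coefficient $1$, and the rest of it restricts to the divisor at level $i$.
By inversion of adjunction \cite{Kawakita} and the $\mbG_m$-action, all these pairs are log canonical.
For $i = 0$ we get
\[
A_\Theta(w) \ge (1-\delta)\frac{w(h_0)}{\deg h} + \epsilon \, w(\Pi) - \sum \epsilon e_i w(F_i).
\]
Now let $m \to \infty$ and then $\delta' \to \delta$.
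\end{proof}

We write $\deg_j$ for the degree in $F_j$, and put $\bS_G(\deg_j) \coloneqq -\bS_G(-\deg_j)$.
Since $R_0[1/\Delta_0]$ has nonnegative $v$-weights, we have $\deg_j \le \wt/\lambda_j$ on $G$.

\begin{Lem}
\label{lem:simple}
Suppose that $\lambda_j \ge 2A$, and let $B$ be a pole of $\prt_j$.
Then $\prt_j$ decreases $\ord_B$ by at most $1$, and $\bS_G(\ord_B) \le \bS_G(\deg_j)$.
\end{Lem}

\begin{proof}
Let $p \ge 1$ be the maximum of $-\ord_B(\prt_j\phi/\phi)$ over $\phi \in \Frac G$, and fix $\phi$ attaining it.
Write $\Frac G = L'(F_j)$, where $L'$ is generated by $R_0$ and the other $F_i$.
Write $\Theta = \theta' \wedge \dlog F_j$ with $\theta'$ a top form of $L'$.
Let $w$ be the Gauss extension of $\ord_B|_{L'}$ with $w(F_j) = 0$.
It is invariant for both gradings, and $w(F_i) = 0$ for all $i$.

We have $\theta' \wedge \dlog\phi = (F_j\prt_j\phi/\phi)\,\Theta$ and $A_\Theta(\ord_B) = 1$.
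Two applications of Lemma~\ref{lem:forms} give
\begin{equation}
\label{eq:Aw}
A_\Theta(w) = A_{\theta'}(\ord_B|_{L'}) \le A_{\theta' \wedge \dlog \phi}(\ord_B) = 1 - p.
\end{equation}
Applying \eqref{eq:taylor} to the derivatives of $g \in G$, we also get
\begin{equation}
\label{eq:wlower}
w(g) \ge \ord_B(g) - p\deg_j(g).
\end{equation}

By \eqref{eq:wlower}, the valuation $w' \coloneqq w + (p/\lambda_j)\wt$ is nonnegative on $G$.
Let $x$ be a low variable with $v(x) = 0$.
By Corollary~\ref{cor:arc}(1), we have $w'(\ini(x)) = \ord_B(\ini(x)) > 0$.
Apply \eqref{eq:regseq} to the regular sequence $F_1,\dots,F_c,\ini(x)$.
Lemma~\ref{lem:adj} then gives
\[
0 < A_\Theta(w') = A_\Theta(w) + pA/\lambda_j \le 1 - p/2.
\]
Hence $p = 1$.

Now $A_\Theta(w) \le 0$ by \eqref{eq:Aw}, and $w(h_0) = \ord_B(h_0) \ge 0$.
So Lemma~\ref{lem:adj} gives $\bS_G(w) \le 0$.
Evaluating \eqref{eq:wlower} on bases compatible with both $\ord_B$ and $-\deg_j$, we obtain $\bS_G(\ord_B) - \bS_G(\deg_j) \le \bS_G(w) \le 0$.
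\end{proof}

\begin{proof}[Proof of \emph{Theorem~\ref{thm:pole}}]
We may assume that $q \coloneqq d_j - \deg z/o$ is positive.
By Lemma~\ref{lem:simple} and normality, the operator $z^{\lceil i/o \rceil}\prt_j^i$ maps $G$ into $G$.
It lowers degrees by $iq$ up to a bounded error, and its kernel consists of the elements with $\deg_j < i$.
Summing the codimensions of these kernels over $i$, as in \eqref{eq:mean}, we get $\bS_G(\deg_j) \le 1/q$.
For any pole $B$, \eqref{eq:regseq} and Lemma~\ref{lem:simple} now give
\[
o/\deg z \le \ord_B(z)/\deg z \le \bS_G(\ord_B) \le 1/q.
\]
This proves the first assertion.

If $\deg z = d_j/2$, then $o = 1$ and equality holds throughout.
In particular $\ord_B(z) = 1$.
Suppose that $\dv z$ has another component $B'$, and take a homogeneous $y$ that vanishes on $B$ but not on $B'$.
Put $i \coloneqq \lfloor m/(2\deg y) \rfloor$, and let $g$ run over lifts of a basis of $\mbC[B']_{m - i\deg y}$.
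The elements $y^i g$ are linearly independent modulo $z$, and they have $\ord_B \ge i$.
As $m$ varies, they form a positive proportion of a basis of $G/(z)$.
Using this basis in \eqref{eq:mean}, we get $\bS_G(\ord_B) > 1/\deg z$, a contradiction.
\end{proof}

\section{Proof of K-stability}
\label{sec:proof}

We now derive a contradiction from the assumption made in \S\ref{sec:opt}.

\subsection{Choice of $\lambda$}

Let $s \ge 0$ be minimal such that $(A + (d_j-1)s)_j$ is admissible.
By Lemma~\ref{lem:adm} and Corollary~\ref{cor:dA}, $s$ is rational and $s \le A$.
If $s = 0$, then Proposition~\ref{prop:G}(2), Lemma~\ref{lem:wronski} and \eqref{eq:Alambda} give $NA < (c+1)A$, contrary to $c \le n$.
Hence $0 < s \le A$.
We put $r \coloneqq A - s$.

Next we decrease the last coordinate only.
For rational $0 < \ell \le A + (d_c-1)s$, let
\[
\lambda[\ell] \coloneqq (A + (d_1-1)s, \ \dots, \ A + (d_{c-1}-1)s, \ \ell).
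\]
The minimality of $s$ and Lemma~\ref{lem:adm} imply the following.
\begin{itemize}
\item[($*$)] If $\lambda = \lambda[\ell]$ is admissible, then $\prt_j$ has a pole for some $j$ such that $\lambda_j = A + (d_j-1)s$.
\end{itemize}
If in addition $r_c \coloneqq \ell - d_c s \ge 0$, then Proposition~\ref{prop:ineq} applies with $r_i = r$ for $i < c$.
It gives
\begin{equation}
\label{eq:main}
(n-c)r + (r - r_c) + \sum r_i/d_i + \Gamma(r_1,\dots,r_c) \le \tau(s) - s.
\end{equation}

\begin{Lem}
\label{lem:top}
If $\lambda[\ell]$ is admissible, then $\ell \ge d_c s$.
\end{Lem}

\begin{proof}
Suppose $\ell < d_c s$.
Then $\lambda[d_c s]$ is admissible, and \eqref{eq:main} with $r_c = 0$ gives $A \le \tau(s) \le (d_1-1)s$.
Hence $A + (d_j-1)s \ge 2A$ for all $j$.

After increasing $\ell$ slightly, we have $G_{\lambda[\ell]} = G'[F_c]$ by Lemma~\ref{lem:adm}(3).
By ($*$), some $\prt_j$ with $j < c$ has a pole.
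Let $x$ be a low variable with $v(x) = 0$.
By Corollary~\ref{cor:arc}(1), Theorem~\ref{thm:pole} applies to $\ini(x)$.
It gives $\deg x \ge d_j/2$.
Since $\deg x < d_j$, it also gives a pole $B$ of $\prt_j$ with $\ord_B(\ini(x)) = 1$.
As $\ini(x) \in G'$, the field $\kappa = \mbC(B)$ is a purely transcendental extension $\kappa'(F_c)$.
We make two observations.

(a) \emph{For every disc $\gamma + t^\tau\eta$ at $B$, the low coordinates of $\bar{x}$ have degree at most $1$ in $\eta$.}
If $\eta^i$ occurs in $\bar{x}_l$, then $i\tau \le a_l\Phi$.
Since $\prt x/\prt\zeta$ is a unit, $x$ has order at most $\tau$ along the disc, so $\Phi \deg x \le \tau$.
Thus $i \le a_l/\deg x$, which is less than $2$ if $a_l < d_1$.

(b) \emph{If $\mathsf{p} \in \Crit(\bar{\kappa})$ and $f(\mathsf{p}) = (0,\dots,0,F_c)$, then all coordinates of $\mathsf{p}$ have trace zero over $\kappa$. In particular $\mathsf{p}$ is not $\kappa$-rational.}
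The cone $\Crit \cap (f_1 = \dots = f_{c-1} = 0)$ has dimension at most $1$, so it is a finite union of $\mbG_m$-orbits.
Hence $\mathsf{p} = (c_l\rho^{a_l})_l$ with $c_l \in \mbC$ and $\rho^{d_c} = F_c$.
The element $\rho$ has degree $d_c$ over $\kappa$, and $0 < a_l < d_c$.
This proves (b).

Put $\varphi \coloneqq \ell/d_c$, which we may assume to be an integer.
Then $\varphi < s \le \lambda[\ell]_i/d_i$ for $i < c$.
By Proposition~\ref{prop:arc} and \eqref{eq:fbar}, there is an arc $\gamma$ at $B$ with
\[
\Phi(\gamma) = \varphi, \qquad \bar{x}(\gamma) \in \Crit, \qquad f(\bar{x}(\gamma)) = (0,\dots,0,F_c).
\]
Let $\gamma = \gamma_1,\dots,\gamma_q$ be its conjugates over $\kappa((t))$.
By (b), $q \ge 2$.
Put $\tau \coloneqq \min_{i \ge 2} \ord_t(\gamma_i - \gamma)$, and let $\eta_i$ be the coefficient of $t^\tau$ in $\gamma_i - \gamma$.
Let $\xi(\eta)$ be the polynomial map $\bar{x}$ of the disc $\gamma + t^\tau\eta$.

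Suppose that this disc has $\Phi < \varphi$.
Then $\xi$ is a nonzero map to $C_X$ that vanishes at all the $\eta_i$, two of which are distinct.
By (a) its low coordinates vanish identically, which is impossible.

So the disc has $\Phi = \varphi$, and $\xi(\eta_i) = \bar{x}(\gamma_i)$.
Let $\gamma^* \in t\kappa[[t]]$ be the mean of the $\gamma_i$, and let $\eta^*$ be the mean of the $\eta_i$.
The point $\mathsf{p} \coloneqq \xi(\eta^*)$ satisfies $f(\mathsf{p}) = (0,\dots,0,F_c)$.
It equals $\bar{x}(\gamma^*)$, so it is $\kappa$-rational.
By (a), its low coordinates are the means of those of the $\bar{x}(\gamma_i)$, and these means vanish by (b).
Hence $\mathsf{p} \in \Crit$, which contradicts (b).
\end{proof}

From now on, let $\ell$ be minimal such that $\lambda[\ell]$ is admissible.
Then $\prt_c$ has a pole by Lemma~\ref{lem:adm}(2).
Define $s' \le s$, $r'$ and $\varepsilon$ by
\[
\ell = A + (d_c-1)s', \qquad r' \coloneqq A - s', \qquad \varepsilon \coloneqq s - s'.
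\]
Then $r = r' - \varepsilon$ and $r_c = r' - d_c\varepsilon$.
Lemma~\ref{lem:top} shows that $0 \le \varepsilon \le r'/d_c$.
Since $\tau(s) \le \tau(s') + M\varepsilon$, the inequality \eqref{eq:main} gives
\begin{equation}
\label{eq:final}
Q \coloneqq (n-c)r + \sum r_i/d_i + \Gamma(r_1,\dots,r_c) + (d_c - M)\varepsilon \le \tau(s') - s'.
\end{equation}

\subsection{Quadratic terms}

We now bound $\tau(s')$ from above.

\begin{Prop}
\label{prop:tau}
Suppose that $Q \ge \chi r'$ for some $\chi > 0$ with $\chi(d_c-2) \ge M-1$.
Then $s' > 0$ and $\tau(s') \le r'$.
If moreover $c \ge 3$ and $k \le c-2$, then $\tau(s') \le r'/2$.
\end{Prop}

\begin{proof}
By \eqref{eq:final}, we have $\chi r' \le (M-1)\max\{s',0\}$.
Since $r' + s' = A > 0$, it follows that $s' > 0$ and $r' \le (d_c-2)s'$.
The latter inequality means $\ell \ge 2A$.

Call a low variable \emph{bad} if $v(x_l) < a_l s'$.
There is at least one bad variable, and $\tau \coloneqq \tau(s') > 0$.
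By Corollary~\ref{cor:arc}(2), the initial form of a bad variable vanishes on every pole of $\prt_c$.
Its $v$-weight is less than $\ell$.
By Theorem~\ref{thm:pole}, every bad variable has weight at least $d_c/2$.
Hence either $k \ge 1$, or $M = d_c/2$ is the weight of a low variable.
In both cases all variables are low.

Suppose first that some bad variable $z$ has weight $a = d_c/2$.
By Theorem~\ref{thm:pole}, $\ini(z)$ generates the ideal of the unique pole.
If $x_l$ is another bad variable, then $\ini(z)$ divides $\ini(x_l)$ in $G_{\lambda[\ell]}$, and hence in $R_0$.
Then $v(x_l - zg) > v(x_l)$ for some $g$ of degree $a_l - a$, contrary to our choice of coordinates.
So $z$ is the only bad variable, $\tau = as'$, and the center of $v$ is the $z$-axis.

Thus $\Delta$ contains a monomial $z^q$, and $q \ge c$ because the $f_j$ have no linear terms.
The $\prt f_j/\prt z$ vanish on the $z$-axis, so $z$ is not indexed by $I_0$.
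By \eqref{eq:index}, the other $n$ variables outside $I_0$ have total weight $1 + (q-1)a$.
In particular $q \ge 2$.
By \eqref{eq:forms},
\[
A \ge \sum\nolimits_{l \notin I_0} v(x_l) \ge s' + (q-1)\tau.
\]
Hence $r' \ge \max\{1,c-1\}\,\tau$, which gives both assertions in this case.

Suppose next that all bad variables are big.
Then $v(x_l) \ge a_l s' - \tau$ for big variables, and $v(x_l) \ge a_l s'$ for the others.
Call a big variable \emph{extremal} if $v(x_l) = a_l s' - \tau$, and let $a$ be the least weight of an extremal variable.
Define a point $\beta$ over $\Frac R_0$ by setting $\beta_l \coloneqq \ini(x_l)$ for the extremal variables of weight $a$, and $\beta_l \coloneqq 0$ otherwise.
It is a nonzero point of $V \subset C_X$, so $\Delta_I(\beta) \ne 0$ for some $I$.
The Jacobian matrix is linear on $V$, and hence $\deg \Delta_I = ca$.

Every monomial of $\Delta_I$ has at most $c$ big factors, so its value is at least $c(as' - \tau)$.
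Equality holds exactly when it has $c$ extremal factors.
For degree reasons, these factors then all have weight $a$, and there is no other factor.
So the initial forms of the terms of least value add up to $\Delta_I(\beta) \ne 0$, and $v(\Delta_I) = c(as' - \tau)$.
By \eqref{eq:index} and \eqref{eq:forms},
\[
A + c(as' - \tau) = A_{dx_{I^c}}(v) \ge \sum\nolimits_{l \notin I} v(x_l) \ge (1 + ca)s' - k\tau.
\]
Thus $r' \ge (c-k)\tau$, and we conclude by Lemma~\ref{lem:num}(3).
\end{proof}

\subsection{Conclusion}

By Lemma~\ref{lem:num}(2), one of the following three cases occurs.

\subsubsection{Case: $c < n$ or $\nu \le c-3$}

We have $(n-c)r \ge r$ if $c < n$, and $\Gamma(r_1,\dots,r_c) \ge r$ if $\nu \le c-3$.
Hence $Q \ge r + \varepsilon = r'$, and Proposition~\ref{prop:tau} applies with $\chi = 1$.
Together with \eqref{eq:final}, it gives $r' \le \tau(s') - s' < r'$, a contradiction.

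\subsubsection{Case: $c = n$ and $d_c \ge 2M$}

By Lemma~\ref{lem:num}(4), either $\Gamma(r_1,\dots,r_c) \ge r_c/2$ or $r_c/d_c = r_c/2$.
Hence $Q \ge (r_c + d_c\varepsilon)/2 = r'/2$, and Proposition~\ref{prop:tau} applies with $\chi = 1/2$.
Since $k = 0$ and $c \ge 3$, we get $r'/2 \le \tau(s') - s' < r'/2$, a contradiction.

\subsubsection{Case: $c = n$, $d_c < 2M$ and $\nu \ge c-2$}
\label{sec:case3}

Put $d \coloneqq d_c$ and $y \coloneqq d - M$.
By Lemma~\ref{lem:border}, we have $\nu = c-2$, $d \ge 5$ and $y > d/4$.
In particular $y \ge 2$.
For any $b$ with $2 \le b \le \min\{a_\nu, d/2\}$, we have
\[
Q \ge \Bigl(1 - \frac{1}{b}\Bigr)(r + r_c) + \frac{2r}{d} + y\varepsilon.
\]
For fixed $r'$, the right-hand side is an affine function of $\varepsilon \in [0,r'/d]$.
Evaluating it at the two endpoints, we obtain
\[
Q \ge \chi_b \, r', \qquad \chi_b \coloneqq \min\Bigl\{ 1, \ 1 - \frac{1}{b} + \frac{1+y}{d} \Bigr\}.
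\]
We have $\chi_2 > 1/2$ and $\chi_2 \ge 1 - (y-1)/d \ge (M-1)/(d-2)$.
So Proposition~\ref{prop:tau} applies with $\chi = \chi_2$.
If $k \le c-2$, we get a contradiction as in the previous case.

Otherwise, let $e$ be as in Lemma~\ref{lem:border}, and take $b = 1+e$.
From $0 < \tau(s') \le r'$ and $\tau(s') \le Ms'$ we get $\tau(s') - s' \le (1-1/M)r'$.
Hence $\chi_b \le 1 - 1/M$.
On the other hand, $y = 1+2e$ and $d \le 2+8e$, so
\[
\chi_b \ge \min\Bigl\{ 1, \ 1 - \frac{1}{1+e} + \frac{1+e}{1+4e} \Bigr\}.
\]
The right-hand side is $1$ if $e \ge 2$.
If $e = 1$, it is $9/10$, while $M \le 7$.
This is again a contradiction.

\medskip

No case can occur, so $X$ is K-stable.
This proves Theorem~\ref{thm:main}. \qed

\end{document}
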